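\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Symm}{{\rm Symm}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\ad}{{\rm ad}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill\rule{2mm}{2mm}\medskip}

\begin{document}
\title{{\bf Automorphy of regular tensor products of $\GL(n)$ in the polarizable case}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take regular algebraic, polarizable, cuspidal automorphic representations of general linear groups, of any ranks and levels, over a totally real or CM field. We prove that the tensor product of their Galois representations is automorphic whenever it is regular and irreducible. The proof also gives base change along non-solvable extensions. For Hilbert newforms the irreducibility hypothesis is not needed.
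\end{abstract}

\begin{quote}
\small\raggedleft\it La terre a diminu\'e, puisqu'on la parcourt maintenant\\ dix fois plus vite qu'il y a cent ans.\\[2mm]
\rm ``Le tour du monde en quatre-vingts jours'', Jules Verne
\end{quote}

\section{Introduction}

In [11], Dieulefait showed that a regular tensor product of the Galois representations of $m$ eigenforms of level $1$ is automorphic. He carries one factor along a ``safe chain'' of congruences, with an automorphy lifting theorem (A.L.T.) at each link, until that factor has complex multiplication. With the same chain, Arias-de-Reyna, Dieulefait and P\'erez [3] treated regular irreducible products of a level $1$ eigenform and a self-dual representation of $\GL_n(\A_\Q)$ of level prime to $3$. On their way to symmetric power functoriality, Newton and Thorne [26] obtained certain products of a Hilbert newform with a symmetric power of another. The products $\GL_2\times\GL_2$ and $\GL_2\times\GL_3$ are known in full by analytic methods [28], [17]. Safe chains also give non-solvable base change for $\GL_2$ when the ground field is $\Q$ [12] or, with some restrictions, one of five real quadratic fields [14].

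Our aim is to remove the restrictions on level, field and rank. We keep the plan of [11], but we do not exhibit the chain: we show that it exists because a certain Hecke algebra has connected spectrum. Mazur proved such a connectedness statement for modular curves ([24], II.10), and Dieulefait and Pacetti [15] proposed using it for functoriality. We prove a version in any rank, with prescribed types, on a definite unitary group. The proof rests on Kneser's argument [20] for Eichler's theorem on orthogonal decompositions of a definite lattice.

The price is that we cannot choose the characteristics $p$ of the congruences. This causes three difficulties:\\
- the residual images might be small;\\
- congruent forms might lie on different components of a local deformation ring at $p$;\\
- $p$ might be $2$.

For the first, we add auxiliary ramification which makes the images large in all characteristics. It plays the role of the good dihedral primes of Khare and Wintenberger [16], but it uses only principal series. For the second, we make the forms Steinberg, hence ordinary, above all small or ramified primes. At the auxiliary primes we use a theorem of Le, Le Hung, Levin and Morra [23], and everywhere else Fontaine--Laffaille theory. For the third, we prove a variant of Thorne's $2$-adic A.L.T. [31] with no condition on the residual images of complex conjugations.

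We write RACP for regular algebraic, cuspidal and polarizable, and $r_\iota(\pi)$ for the Galois representation attached to such a $\pi$ and to $\iota:\bar\Q_p\cong\C$. A Galois representation is {\it regular} if its Hodge--Tate weights at each embedding are distinct. Here is the main result.

\begin{teo}\label{main}
Let $L$ be a totally real or CM field. For $i=1,\dots,m$, let $\pi_i$ be a RACP automorphic representation of $\GL_{n_i}(\A_{F_i})$, where $F_i$ is a subfield of $L$. Suppose that, for one $\iota$, the representation
$$R=\bigotimes_i r_\iota(\pi_i)|_{G_L}$$
is regular and irreducible. Then $R\cong r_\iota(\Pi)$ for a RACP automorphic representation $\Pi$ of $\GL_{n_1\cdots n_m}(\A_L)$.
\end{teo}

In the corollaries, Hilbert newforms have arbitrary level and character, and the weights of each one are at least $2$ and of equal parity.

\begin{cor}\label{hilbert}
Let $f_1,\dots,f_m$ be Hilbert newforms over a totally real field, and let $a_i\geq1$, with $a_i=1$ if $f_i$ has CM. If $\bigotimes_i\Symm^{a_i}r_\iota(f_i)$ is regular, it comes from an isobaric automorphic representation and its $L$-function is entire. This representation is cuspidal if at most one $f_i$ has CM.
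\end{cor}

\begin{cor}\label{bc}
A Hilbert newform over a totally real field $F$ has a base change to every totally real finite extension of $F$.
\end{cor}

Remarks: the theorem of [11] is Corollary \ref{hilbert} over $\Q$, with level $1$ and all $a_i=1$. In Theorem \ref{main}, irreducibility is the condition that should correspond to cuspidality. By Lemma \ref{reg} it follows from regularity if one factor is irreducible and each of the others comes from a $\pi_i$ with a Steinberg place. We do not treat reducible products beyond Corollary \ref{hilbert}. Regularity and polarizability are essential to the method, which says nothing, for instance, about the product of three forms of weight $2$.

\section{In which notation is fixed and known results are recalled}

CM fields are totally imaginary, $F^+$ is the maximal totally real subfield of $F$, and $c$ is complex conjugation. A {\it solvable extension} is a tower of cyclic extensions of CM fields. The residue field at $v$ is $k(v)$, of order $q_v$. The cyclotomic character $\eps$ has Hodge--Tate weight $-1$, and a bar denotes semisimplified reduction. Coefficient rings $\OO$, with uniformizer $\varpi$, fraction field $E$ and residue field $k$, are enlarged when necessary.

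We use ``polarized'', ``totally odd'' and ``potentially diagonalizable'' as in [5]. {\it Automorphic} means of the form $r_\iota(\Pi)$ with $\Pi$ RACP. Such a representation is totally odd and polarized, and at every finite place it is pure and compatible with the local Langlands correspondence ([5], Theorem 2.1.1, and [8]).

A {\it form} of rank $n$ over a CM field $F$ is a RACP representation $V$ of $\GL_n(\A_F)$ with $V^c\cong V^\vee$. We put $V_\iota=r_\iota(V)$, so that $V_\iota^c\cong V_\iota^\vee\eps^{1-n}$. The group $\Aut(\C)$ acts on forms with finite orbits. We say that $V$\\
- has {\it weight zero} if its Hodge--Tate weights are $0,\dots,n-1$ at each embedding;\\
- is {\it Steinberg} at $v$ if $V_v$ is an unramified twist of the Steinberg representation;\\
- has {\it type} $\tau=\bigoplus\chi_j$ at $u$, for characters $\chi_j$ of $k(u)^\times$, if its parameter at $u$ has no monodromy and restricts to $\tau$ on inertia.

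A condition at $u$ is understood to include the conjugate dual condition at $u^c$. For a prime $t$, the {\it $t$-part} of $\tau$ is the sum of the $t$-primary parts of the $\chi_j$. If $V$ is Steinberg somewhere, each $V_\iota$ is semisimple and indecomposable on every open subgroup. It is therefore {\it Lie-irreducible}, that is, irreducible on every open subgroup.

We shall use the following facts.

\medskip\noindent{\bf (F1)} ([4]; [5], Section 2.2.) Automorphy of a tensor product of restrictions of automorphic representations is independent of $\iota$. It is preserved by $\Aut(\C)$ and by algebraic twists. It ascends and descends along solvable Galois extensions of CM or totally real fields over which the product is irreducible.

\medskip\noindent{\bf (F2)} ([5], Theorem 4.2.1.) Let $L$ be CM, and let $\rho,\rho'$ be regular polarized $\ell$-adic representations of $G_L$ of dimension $N$, with the same multiplier and reduction, both potentially diagonalizable above $\ell$. Suppose that $\ell\geq2(N+1)$, that $\zeta_\ell\notin L$ and that $\bar\rho|_{G_{L(\zeta_\ell)}}$ is irreducible. If $\rho'$ is automorphic, so is $\rho$. Fontaine--Laffaille representations are potentially diagonalizable, and this property is preserved by restriction and tensor product.

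\medskip\noindent{\bf (F3)} ([5], Theorem 4.4.1 and Lemmas 1.3.2, 1.3.4.) Let $V$ be a form of rank $n$ over $F$, with $F/F^+$ unramified at all finite places. Let $\iota$ lie above $\ell>2(n+1)$, with $\zeta_\ell\notin F$, $V_\iota$ potentially diagonalizable above $\ell$ and $\bar V_\iota|_{G_{F(\zeta_\ell)}}$ irreducible. Take a finite set of places of $F^+$, split in $F$, including those above $\ell$ and those where $\bar V_\iota$ ramifies. At one place $v$ above each, choose a local lift $\rho_v$ of $\bar V_\iota$. If $v\mid\ell$, assume it is crystalline, regular and potentially diagonalizable. If $v\nmid\ell$, assume $H^0(G_{F_v},\ad\rho_v(1))=0$, which holds for pure lifts. Then there is a form $V'$ with $\bar V'_\iota\cong\bar V_\iota$, unramified above $\ell$ and outside the chosen set. At $v\mid\ell$, $V'_\iota$ is potentially diagonalizable with the weights of $\rho_v$. At the other chosen $v$, it agrees with $\rho_v$ on inertia.

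\medskip\noindent{\bf (F4)} ([5], Proposition 5.3.2.) For a regular compatible system over $L$ and all $\ell$ in a set of density one, every irreducible $\ell$-adic member has reduction irreducible on $G_{L(\zeta_\ell)}$.

\medskip\noindent{\bf (F5)} ([27], Theorems 2.1 and 1.7.) A pure, regular, totally odd, polarized compatible system is a sum of potentially automorphic systems, and an automorphic system is irreducible above a set of primes of positive density. So if one member of such a system is irreducible, then so are all members above a set of primes of positive density.

\medskip\noindent{\bf (F6)} ([10], Lemma 4.1.2.) Finite Galois extensions of finitely many non-archimedean completions of $F^+$ can be realized by a totally real solvable Galois extension, linearly disjoint from any given finite extension.

\begin{lema}\label{reg}
Let $\rho_1,\rho_2$ be Hodge--Tate representations of $G_L$, with $\rho_1$ Lie-irreducible and $\rho_2$ irreducible. If $\rho_1\otimes\rho_2$ is regular, it is irreducible. Hence it is Lie-irreducible if $\rho_2$ is.
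\end{lema}

Proof: let $H$ be the identity component of the Zariski closure of the image of $\rho_1\oplus\rho_2$. It is reductive, and by Sen's theorem and regularity its weights on $\rho_1\otimes\rho_2$ have multiplicity one. Suppose a simple factor of $H$, with a root $\alpha$, acts non-trivially on both $\rho_i$. Then $\rho_i$ has weights $\lambda_i$ and $\lambda_i+\alpha$, so $\lambda_1+\lambda_2+\alpha$ occurs twice, which is impossible. Thus the product of the simple factors acting non-trivially on $\rho_1$ is irreducible on $\rho_1$ and trivial on $\rho_2$. Every subrepresentation is therefore $\rho_1$ tensored with a subrepresentation of $\rho_2$. \qed

The next lemma supplies lifts for (F3).

\begin{lema}\label{lifts}
Let $q_v\equiv1\pmod\ell$, and let $\bar\rho:G_{F_v}\to\GL_n(\bar\F_\ell)$ be continuous.\\
(a) If $\bar\rho$ is unramified with unipotent Frobenius, it has a Steinberg lift.\\
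(b) If $\bar\rho$ restricts to $\bigoplus\bar\chi_j$ on inertia, for characters $\chi_j:k(v)^\times\to\bar\Q_\ell^\times$, it has a lift which restricts to $\bigoplus\chi_j$.\\
In both cases the lift $\rho$ can be chosen with $H^0(G_{F_v},\ad\rho(1))=0$.
\end{lema}

Proof: (a) Lift Frobenius to a triangular matrix $\Phi$ with diagonal $1,q_v,\dots,q_v^{n-1}$. Choose a monodromy operator of rank $n-1$ for $\Phi$, and multiply it by a large power of $\ell$.

(b) After splitting into isotypic parts for inertia and twisting, we may assume that $\bar\rho$ is unramified. Let $\zeta_j$ be the value of $\chi_j$ on a generator of $k(v)^\times$. Lift Frobenius to a triangular $\Phi$ whose diagonal entries $\phi_j$ have pairwise differences of valuation less than $\delta$. This is possible for any $\delta>0$ if $\OO$ is ramified enough. Send the generator to
$$1+\sum_j(\zeta_j-1)\prod_{i\neq j}\frac{\Phi-\phi_i}{\phi_j-\phi_i}.$$
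This matrix commutes with $\Phi$ and has eigenvalues $\zeta_j$. For small $\delta$ it reduces to $1$, and $\phi_i\neq q_v\phi_j$ for all $i,j$. \qed

\section{In which local representations are linked}

Let $K$ be a finite extension of $\Q_l$, where $l=p$ is allowed. The following relation is a potential form of the relation $\sim$ of [5]. A similar one appears in [13].

\medskip\noindent{\bf Definition}: Two representations $\rho,\rho':G_K\to\GL_n(\bar\Q_p)$ are {\it linked} if there are a finite extension $K'/K$, a complete Noetherian local $\OO$-domain $B$, a continuous $\rho_B:G_{K'}\to\GL_n(B)$, and two $\OO$-points of $B$ at which $\rho_B$ is isomorphic over $\bar\Q_p$ to $\rho|_{G_{K'}}$ and to $\rho'|_{G_{K'}}$. If $l=p$, we require all $\bar\Q_p$-points of $B$ to be semistable with the same labelled Hodge--Tate weights.\medskip

Enlarging $\OO$ is harmless, since every geometric component of $B$ passes through both points. Links are preserved by restriction, by duality, and by tensoring with a fixed representation (de Rham if $l=p$).

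Let $R_{K'}$ be the reduced $\OO$-flat quotient of the lifting ring of the trivial residual representation of $G_{K'}$. If $l=p$, take instead its semistable quotient with the regular weights under consideration [18]. It is equidimensional of dimension $1+n^2$ if $l\neq p$, and $1+n^2+[K':\Q_p]n(n-1)/2$ if $l=p$. Its generic fibre is formally smooth at pure points ([5], Section 1.3; [1], Theorem 1.2.7).

\begin{lema}\label{comp}
Let $\rho,\rho':G_K\to\GL_n(\OO)$ be pure and linked, and regular if $l=p$. For every sufficiently large $K'$, each lies on a unique irreducible component of $\Spec R_{K'}$. This component is the same for both and is geometrically irreducible.
\end{lema}

Proof: uniqueness and geometric irreducibility hold because the points are smooth and rational. For large $K'$ the family $\rho_B$ is residually trivial, so its two specializations lie on one component. It remains to see that the component does not depend on the lattice, and we argue as in [5], Lemma 1.4.1. Let $\rho$ and $g\rho g^{-1}$ both be integral. We may assume $g\in\SL_n(E)$. Writing $g$ as a product of elementary matrices, we find $g(x)\in\SL_n(E[x])$ with $g(0)=1$ and $g(\varpi)=g$. For large $K'$, the family $g(x)\rho g(x)^{-1}$ maps $G_{K'}$ into $1+\varpi M_n(\OO[x])$. So it joins the two points over $\OO[[x]]$. \qed

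We need the following case of [23], Theorem 7.3.2. Here $\omega$ is the Teichm\"uller lift of $\bar\eps$, and we have symmetrized the polynomial of loc.\ cit.\ so that the order of the exponents does not matter.

\medskip\noindent{\bf (F7)} For each $n$ there is a non-zero $P\in\Z[X_1,\dots,X_n]$ with this property. Let $p$ be a prime, let $0\leq a_j<p-1$, and suppose $P(a)\not\equiv0\pmod p$. Let $\bar\rho:G_{\Q_p}\to\GL_n(k)$ be semisimple, with $k$ any sufficiently large finite field of characteristic $p$. Then the potentially crystalline lifting ring of $\bar\rho$ over $W(k)$, of weights $0,\dots,n-1$ and type $\bigoplus\omega^{a_j}$, is zero or a domain.\medskip

At a place $u$ with $F_u=\Q_p$, call a type $\tau$ {\it generic} if $\iota^{-1}\tau$ satisfies this condition for {\it every} $\iota:\bar\Q_p\cong\C$.

\begin{prop}\label{links}
Let $V,V'$ be forms of rank $n$ and weight zero over $F$, with $\bar V_\iota\cong\bar V'_\iota$ irreducible of characteristic $p$. Then $V_\iota$ and $V'_\iota$ are linked at $v$ in each of these cases:\\
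(a) $v\nmid p$, and inertia acts on both through a finite quotient;\\
(b) both forms are Steinberg at $v$;\\
(c) $v\mid p$, $p>n$, $F_v/\Q_p$ is unramified, and both forms are unramified at $v$.\\
Moreover:\\
(d) if $F_v=\Q_p$ and both forms have the same generic type at $v$, then some $\Aut(\C)$-conjugate of $V$ has reduction $\bar V_\iota$ and is linked to $V'$ at $v$ and $v^c$.
\end{prop}

Proof: (a) Over some $K'$ both are unramified, with Frobenius matrices $\Phi,\Phi'\equiv1\pmod{\varpi^2}$. Use $\Phi+x(\Phi'-\Phi)/\varpi$ over $\OO[[x]]$, with the points $x=0,\varpi$.

(b) If $v\nmid p$, they differ by an unramified character, which we link to $1$ as in (a). Let $v\mid p$. The normalized slopes of the semistable module are $s,s+1,\dots,s+n-1$, and comparison with the Hodge--Tate weights gives $s=0$. Weak admissibility then forces the kernel of the $i$-th power of monodromy to be admissible, with weights $0,\dots,i-1$. So, up to unramified twists which we again link as in (a), both representations are upper triangular with diagonal $1,\eps^{-1},\dots,\eps^{1-n}$.

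We build an upper triangular representation over $E[x]$, with this diagonal and entries of bounded degree, equal to the given ones at $x=0$ and $x=\varpi$. The first superdiagonal consists of cocycles, which we interpolate linearly. For $j\geq2$, the obstruction to filling in the $j$-th superdiagonal lies in a sum of copies of $H^2(G_{F_v},E(j))=0$. Once it is filled in, we correct it at the two points by adding cocycles linear in $x$. Conjugation by a constant diagonal matrix makes all entries integral. Every specialization is ordinary with cyclotomic graded pieces, hence semistable ([25], Proposition 1.28).

(c) The Fontaine--Laffaille lifting ring is a power series ring over $\OO$ ([10], Section 2.4.1).

(d) After a ramified extension of $\OO$, both local representations have lattices with the same semisimple reduction. They give two points of the ring in (F7). That ring is a domain for all large $k$, so the inertia subgroup of $\Gal(\bar\Q_p/\Q_p)$ permutes its geometric components transitively. Choose $\gamma$ in this subgroup moving the first point to the component of the second. The conjugate of $V$ by $\iota\gamma\iota^{-1}$ has Galois representation $\gamma\circ V_\iota$, whose reduction is $\bar V_\iota$. This gives the link at $v$, and conjugate self-duality gives it at $v^c$. \qed

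\section{In which an A.L.T. is proved in every characteristic}

{\bf Definition}: A finite subgroup of $\GL_N(\bar\F_p)$ is {\it ample} if it has a perfect normal subgroup $H_0$, of index prime to $p$, such that $H^1(H_0,M_N(\bar\F_p))=0$ and $M_N(\bar\F_p)$ is spanned by the eigenprojectors of the elements of $H_0$ with $N$ distinct eigenvalues.\medskip

An ample image is irreducible and remains ample over solvable extensions.

\begin{teo}\label{alt}
Let $L$ be a CM field, $p$ any prime and $N\geq2$. Let $\rho,\rho':G_L\to\GL_N(\bar\Q_p)$ be almost everywhere unramified, de Rham, regular and pure at all finite places. Suppose that both are conjugate self-dual with multiplier $\eps^{1-N}$ and totally odd, and that:\\
1) $\bar\rho\cong\bar\rho'$ has ample image;\\
2) $\rho$ and $\rho'$ are linked at every finite place;\\
3) $\rho'$ is automorphic.\\
Then $\rho$ is automorphic.
\end{teo}

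For odd $p$ this is essentially Thorne's minimal A.L.T. [30], in the semistable version of [7] and [3]. For $p=2$, the theorem of [31] assumes potential crystallinity and, for even $N$, ``strong residual oddness'', which we cannot guarantee along our chains. The proof is the Taylor--Wiles--Kisin argument [19]. What is new is the relation in Step 3 and its use in Step 5.\medskip

Proof: {\it Step 1: deformation rings.} Choose lattices with equal reductions. By (F1), (F6) and Lemma \ref{comp}, we may assume the following. The field $L$ contains $\Q(\sqrt{-1},\sqrt7)$, so $L/L^+$ is unramified at all finite places, and $4\mid[L^+:\Q]$. There is a finite set $T$ of places of $L^+$, containing the infinite places, those above $p$, those where $\rho$ or $\rho'$ ramifies, and at least one finite place prime to $p$. Each finite $v\in T$ splits in $L$, and at $v$ the representations $\rho,\rho'$ lie on a unique common component $\Spec B_v$ as in Lemma \ref{comp}.

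Let $\mathcal G_N=(\GL_N\times\GL_1)\rtimes\{1,j\}$ be the group of [10], Section 2.1. Total oddness lets us extend $\rho,\rho'$ to $r,r':G_{L^+}\to\mathcal G_N(\OO)$, with the same reduction $\bar r$ and the same multiplier $\mu$, where $\mu(c_v)=-1$ for all $v\mid\infty$. A lift with multiplier $\mu$ sends $c_v$ to $(A_v,1)j$ with $A_v$ symmetric. So the lifting ring $B_v$ at $v\mid\infty$ is the power series ring in the $N(N+1)/2$ entries of a symmetric matrix. The ring $B=\widehat\bigotimes_{v\in T}B_v$ is a domain ([6], Lemma 3.3) of dimension $1+N^2\#T$.

For a finite set $Q$ of split places outside $T$, let $R_Q$ classify the deformations of $\bar\rho$, unramified outside $T\cup Q$, which are conjugate self-dual with multiplier $\eps^{1-N}$ for a symmetric pairing. This is a closed condition, because deformations are determined by their traces and the pairing is unique up to a scalar.

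Let $R^\square_Q$ classify the lifts of $\bar r$ with multiplier $\mu$, unramified outside $T\cup Q$, together with a matrix congruent to $1$ at each place of $T$ but one. A lift amounts to a deformation, a basis up to scalars, and a scaling of the pairing. So $R_Q^\square$ is a power series ring over $R_Q$ in $N^2\#T$ variables. Conjugating the local restrictions by the extra matrices makes it an algebra over the completed tensor product $R^{\rm loc}$ of the full lifting rings at $T$.\medskip

{\it Step 2: Taylor--Wiles sets.} Call $Q$ a Taylor--Wiles set of level $a$ if its places split in $L(\zeta_{p^a})$ and have Frobenius with distinct eigenvalues on $\bar\rho$. Write $\ad=\ad\,\bar r$. By the Greenberg--Wiles formula, the relative tangent space of $R_Q^\square$ over $R^{\rm loc}$ has dimension
$$N\#Q+\dim H_Q-\dim H^0(G_{L^+},\ad(1)),$$
where $H_Q\subset H^1(G_{L^+,T},\ad(1))$ consists of the classes that are locally trivial at $Q$.

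Put $L_\infty=L(\mu_{p^\infty})$, and let $\kappa$ be a cocycle whose class is non-zero on $G_{L_\infty}$. The group $\bar\rho(G_{L_\infty})$ contains $H_0$ with index prime to $p$, so its $H^1$ with values in $\ad$ vanishes. Hence $\kappa(\tau)\neq0$ for some $\tau\in G_{L_\infty}\cap\ker\bar\rho$. By ampleness there is $\sigma\in G_{L_\infty}$ such that $\bar\rho(\sigma)$ has distinct eigenvalues and an eigenprojector $e$ with ${\rm tr}(e\kappa(\tau))\neq0$. Replacing $\sigma$ by $\tau\sigma$ if necessary, we have ${\rm tr}(e\kappa(\sigma))\neq0$. A place with Frobenius close to $\sigma$ therefore detects $\kappa$.

So there are sets $Q_a$ of every level $a$, of one cardinality $h$, with $H_{Q_a}\subset H^1(\Gal(L_\infty/L^+),Z(1))$, where $Z\subset\ad$ is the line of scalars. Also $H^0(\ad(1))=H^0(Z(1))$. For odd $p$, $\Gal(L_\infty/L^+)$ is the product of $\Z_p$ and a group of order prime to $p$, so this $H^1$ and this $H^0$ have equal dimension. For $p=2$ the group is $\Z/2\times\Z_2$, and the dimensions are $2$ and $1$. Thus $R^\square_{Q_a}$ is a quotient of $R^{\rm loc}[[x]]=R^{\rm loc}[[x_1,\dots,x_g]]$, where $g=Nh$ for odd $p$ and $g=Nh+1$ for $p=2$.\medskip

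{\it Step 3: a relation when $p=2$.} We claim that
$$\prod_{v\mid\infty}\det A_v\quad\mbox{is a square in }R_Q^\square/\varpi.\qquad(*)$$
It suffices to prove this in each finite quotient $R$ of $R_Q^\square/\varpi$. There $\mu=1$, so the determinant of the $\GL_N$-component gives a homomorphism $\phi:G_{L^+}\to R^\times/R^{\times2}$. It sends $c_v$ to $\det A_v$, whatever the local basis.

Let $\lambda$ be a character of $R^\times/R^{\times2}$. Consider the cup product of $\lambda\circ\phi$ with the quadratic character of $L/L^+$, in the Brauer group of $L^+$. Its invariant is zero at places split in $L$. It is zero at the other finite places too, since both characters are unramified there. At a real place it is non-zero exactly when $\lambda\phi(c_v)=-1$. The invariants sum to zero, so $\lambda(\prod_v\det A_v)=1$ for every $\lambda$. This proves $(*)$.\medskip

{\it Step 4: patching.} Let $G$ be a definite unitary group in $N$ variables for $L/L^+$, quasi-split at all finite places. We use base change and descent for $G$ [22], and algebraic modular forms as in [31], Section 4. Choose a level at which $\rho'$ occurs which is hyperspecial outside $T$, Iwahori above $p$, and torsion-free at one place.

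For $Q=Q_a$, let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{v\in Q}(k(v)^\times)^N$. At $Q$, take as level the kernel of the map from the Iwahori subgroups onto $\Delta_Q$. Let $M_Q$ be the $\OO$-module of forms of this level and of the weight of $\rho'$. We localize it at $\bar\rho$, and at the eigenvalues of the $U_v$-operators given by an ordering of the Frobenius eigenvalues at each $v\in Q$. It is an $R_Q$-module, because each of its eigensystems has a totally odd Galois representation lifting the irreducible $\bar\rho$. Since stabilizers are trivial, it is free over $\OO[\Delta_Q]$, and its coinvariants are the corresponding forms of Iwahori level.

At $v\in Q$ every lift of $\bar\rho$ is a sum of residually distinct characters. So each automorphic representation contributing to $M_Q$ is an irreducible principal series at $v$. The localization picks out one line in it, on which $\Delta_Q$ acts through these characters. Hence the diamond action comes from the natural map $\OO[\Delta_Q]\to R_Q$, and the coinvariants form a Hecke-stable lattice in a module isomorphic to $M_\emptyset[1/p]$. There are finitely many such lattices up to isomorphism, so we may assume that the lattice is independent of $a$.

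Patching the modules $M_{Q_a}\otimes_{R_{Q_a}}R^\square_{Q_a}$ as in [19], Section 3.3, we obtain:\\
- a quotient $R_\infty$ of $R^{\rm loc}[[x]]$, with a surjection onto $R^\square_\emptyset$;\\
- a map to $R_\infty$ from a power series ring $\Lambda$ over $\OO$ in $Nh+N^2\#T$ variables;\\
- an $R_\infty$-module $M_\infty$, finite and free over $\Lambda$.\\
The ideal $\mathfrak a$ generated by the $Nh$ diamond variables maps to zero in $R^\square_\emptyset$, and $M_\infty/\mathfrak a$ has the same support as $M_\emptyset\otimes R^\square_\emptyset$. The lifting rings at the finite places of $T$ act on $M_\infty$ through the quotients of Section 3. If $p=2$, then $(*)$ holds in $R_\infty/\varpi$ by compactness.\medskip

{\it Step 5: the support.} Let $Y$ be an irreducible component of the support of $M_\infty$ through the point $r'$. Then $\dim Y=\dim\Lambda$. Also $Y\subset\Spec B[[x]]$, since $r'$ lies on a unique local component at each place. It suffices to show $r\in Y$, for then $r$ lies in the support of $M_\infty/\mathfrak a$ and $\rho$ is automorphic. For odd $p$ the dimensions agree, so $Y=\Spec B[[x]]$, which contains $r$.

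Let $p=2$. By $(*)$, the kernel of $R^{\rm loc}[[x]]\to R_\infty$ contains an element
$$f\equiv y^2-\prod_{v\mid\infty}\det A_v\pmod\varpi .$$
Both $Y$ and $r$ lie in $\Spec B[[x]]/(f)$. We show that $f$ is a non-zero prime element of $B[[x]]$. This scheme then equals $Y$ by dimension, and we are done.

Write $B[[x]]=B_0[[z]]$, where $B_0$ comes from the finite places, and let $\bar f\in k[[z]]$ be the reduction of $f$ modulo $\mathfrak m_{B_0}$. The square $\bar y^2$ involves only squares of monomials. In characteristic $2$, the differential of $\det$ on symmetric matrices is $\det A\sum_i(A^{-1})_{ii}\,dA_{ii}$. If some $\bar A_v$ is not alternating, neither is its inverse, so $\bar f$ has a linear term. Then $B_0[[z]]/(f)$ is a power series ring over $B_0$.

Otherwise $\bar f$ has no linear term. Put each $\bar A_v$ in standard symplectic form, and vary only the diagonal entries $a_v,b_v$ of its first $2\times2$ block. Then $\det A_v=1+a_vb_v$. As there are at least two real places, the quadratic part of $\bar f$ has polar form of rank at least $4$. So it is not a product of linear forms over any field.

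Embed $B_0$ by a local map in a complete discrete valuation ring $D$. Then $f$ is irreducible in the factorial ring $D[[z]]$, hence prime. After a linear change of variables, Weierstrass preparation shows that $B_0[[z]]/(f)$ and $D[[z]]/(f)$ are both free on $1,z_1$ over the power series rings in the other variables. So the first embeds in the second and is a domain. \qed

\section{In which principal series places make residual images large}

{\bf Definition}: Let $n\geq2$, and let $t>\max(n,5)$ be a prime different from $p$. A representation into $\GL_n(\bar\F_p)$ is {\it $t$-large} if, up to conjugation, its image has a normal subgroup $\Gamma=\SL_n(q)$ or $\SU_n(q)$ of order divisible by $t$, with $q$ a power of $p$.\medskip

Then $q^n+1\geq t$, so $q$ is large when $t$ is. The normalizer of $\Gamma$ is generated by the scalars and $\GL_n(q)$, respectively ${\rm GU}_n(q)$. So the image modulo $\Gamma$ is abelian of order prime to $p$. The property survives restriction to a subgroup of index less than $t$, because $\Gamma$ is generated by its elements of order $t$.

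\begin{lema}\label{ample}
Let $\bar\rho_1$ be $t$-large of dimension $n$. Let $\bar\rho_2$ have dimension $d$, and be either a character or $t'$-large, where $t'$ does not divide the order of the image of $\bar\rho_1$. If $t,t'$ are large in terms of $n,d$, then $\bar\rho_1\otimes\bar\rho_2$ has ample image.
\end{lema}

Proof: let $\Gamma$ be as in the definition, written in an orthonormal basis in the unitary case. Let $A$ be its diagonal subgroup, of order prime to $p$. Let $\Gamma_i\cong\SL_2(q)$ be the block subgroup in positions $i,i+1$. The $\Gamma_i$ generate $\Gamma$.

We first show $H^1(\Gamma,M_n)=0$. The centre of $A\Gamma_i$ has order prime to $p$, and its invariants in $M_n$ are $M_2\oplus\bar\F_p^{\,n-2}$. So $H^1(A\Gamma_i,M_n)$ embeds in $H^1(\Gamma_i,M_2\oplus\bar\F_p^{\,n-2})$. This vanishes, since for large $q$ the group $\SL_2(q)$ is perfect and its natural module has no self-extensions [2]. Now normalize a cocycle on $\Gamma$ to vanish on $A$. On $A\Gamma_i$ it is the coboundary of an $A$-invariant, hence diagonal, matrix $X_i$. Choose a diagonal $X$ such that, for every $i$, the entries $i$ and $i+1$ of $X-X_i$ are equal. The cocycle is the coboundary of $X$ on each $\Gamma_i$, hence on $\Gamma$.

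Next, the $\Gamma$-conjugates of diagonal matrices span $M_n$. Indeed, a suitable $\Gamma_1$-conjugate of the matrix unit $E_{11}$ has non-zero $(1,2)$ entry. Decomposing it under $A$ gives $E_{12}$, and signed permutations give all $E_{ij}$.

If $d>1$, let $\Gamma',A'$ be the corresponding groups for $\bar\rho_2$; otherwise let them be trivial. By Goursat's lemma and the hypothesis on $t'$, the derived group of the image of $\bar\rho_1\oplus\bar\rho_2$ is $\Gamma\times\Gamma'$. Let $H_0$ be its image in $\GL_{nd}$. The K\"unneth formula gives $H^1(H_0,M_{nd})=0$. As the finite fields are large, some element of $A\times A'$ has $nd$ distinct eigenvalues. Its eigenprojectors are the $E_{ii}\otimes E_{jj}$, whose conjugates span $M_{nd}$. \qed

A {\it system of blocks} is a direct sum decomposition whose summands are permuted by the group. An irreducible representation is {\it primitive} if it has no system of two or more blocks. To control blocks we use Caruso's bound on tame inertia weights (see [9]).

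\medskip\noindent{\bf (F8)} Let $K'/\Q_p$ have ramification index $e$, and let $\rho$ be a semistable representation of $G_{K'}$ with weights in $[0,h]$, where $eh<p-1$. Then each character of inertia in $\bar\rho$ has the form $\omega_f^{-\sum_{i<f}a_ip^i}$ with $0\leq a_i\leq eh$, where $\omega_f$ is a fundamental character of $I_{K'}$ of some level $f$.

\begin{lema}\label{blocks}
Let $K/\Q_p$ be unramified. Let $\rho$ be an $n$-dimensional representation of $G_K$, with weights in $[0,h]$, $h\geq1$, which becomes crystalline over a totally ramified $K'/K$ of degree $e$. Suppose that $neh<p-1$ and that $e$ has no prime factor $\leq n$. Then $I_K$ fixes each block of any system of blocks in the reduction of any lattice.
\end{lema}

Proof: wild inertia fixes the blocks because $p>n$. Suppose $I_{K'}$ has an orbit of length $r$. The sum of the blocks in it is induced, so it has constituents $\theta$ and $\theta\kappa$ with $\kappa$ of order $r$. Write them as in (F8) with a common $f$ and digits $a_i,a'_i$. Then $\sum r(a_i-a'_i)p^i\equiv0\pmod{p^f-1}$, and each coefficient has absolute value less than $p-1$. So all coefficients vanish and $r=1$. Thus $I_K$ acts on the blocks through a group of order dividing both $e$ and $n!$, hence trivially. \qed

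\begin{lema}\label{prim}
A regular compatible system whose members are all Lie-irreducible has primitive reductions above a set of primes of density one.
\end{lema}

Proof: by (F4) we need only consider irreducible reductions. For large $\ell$, the action on a system of blocks is unramified at $\ell$, by Lemma \ref{blocks} applied to a twist. By Hermite's theorem only finitely many such actions are possible. Suppose one of them, transitive on at least two blocks, occurs for infinitely many $\ell$. Some element fixes no block. The Frobenius elements acting like it have trace zero modulo infinitely many primes, hence trace zero. So the trace vanishes on a coset of an open subgroup. This is absurd, since by Lie-irreducibility such a coset spans the matrix algebra. \qed

The next lemma uses class field theory to exclude reducibility, in the manner of Serre [29]. We write $\tilde F$ for the Galois closure of $F$ over $\Q$.

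\begin{lema}\label{cft}
Let $V$ be a form of rank $n\geq2$ over $F$, let $\iota$ lie above $p$, and let $t>n$ be a prime different from $p$. Suppose that at each ramified place prime to $p$, $V$ is either Steinberg or has a type whose $t$-part has order dividing $t$. Let $\alpha\in F^\times$ be a unit outside the Steinberg places, and also a unit above $p$ unless $V$ has weight zero. Suppose that $\alpha$ is a $t$-th power modulo all the places of the second kind except exactly one, where the $t$-part of the type is $\chi\oplus1^{n-1}$ with $\chi\neq1$. If $\bar V_\iota$ is reducible, then $t$ divides $\#k(\mathfrak p)^\times$ for the primes $\mathfrak p\mid p$ of $\tilde F$.
\end{lema}

Proof: let $Y$ be a constituent of dimension $y$, with $0<y<n$, and put
$$\theta=(\det Y)^n(\det\bar V_\iota)^{-y}.$$
Reciprocity gives $\prod_v\theta_v(\alpha)=1$. At a Steinberg place prime to $p$, the local constituents are $\bar\psi\bar\eps^{-i}$ for $0\leq i<n$, so $\theta_v=\bar\eps^{\,b}$ with $|b|\leq n^3$. In weight zero this also holds at Steinberg places above $p$, by the proof of Proposition \ref{links}(b). At the other places above $p$, the element $\alpha$ is a unit and $\theta_v$ on units factors through $k(v)^\times$. So all these factors have order dividing $\#k(\mathfrak p)^\times$.

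At a place prime to $p$ of type $\bigoplus\chi_j$, the character $\theta_v$ on units is $\prod\bar\chi_j^{\,m_j}$ with $m_j\in\{n-y,-y\}$. Exactly one of these factors has order divisible by $t$, and the remaining places contribute $1$. The lemma follows. \qed

\begin{lema}\label{large}
Let $V$ be a form of rank $n\geq2$ over $F$, with $\bar V_\iota$ irreducible of characteristic $p$. Let $t>\max(n,5)$ be a prime different from $p$, and let $\Omega/F$ be finite Galois. Suppose that:\\
1) the action of $G_F$ on any system of blocks of $\bar V_\iota$ factors through $\Gal(\Omega/F)$;\\
2) every class in $\Gal(\Omega/F)$ is the Frobenius class of a place prime to $p$, unramified in $\Omega$, where $V$ has a type with multiplicity-free $t$-part;\\
3) at some place prime to $p$, $V$ has a type with $t$-part $\chi\oplus1^{n-1}$, with $\chi$ of order $t$.\\
Then $\bar V_\iota$ is $t$-large.
\end{lema}

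Proof: at a place as in (2), the local image is abelian and inertia has $n$ distinct characters. Inertia fixes each block, so each block is a sum of inertial eigenlines, and Frobenius fixes it too. By (1) and (2), $\bar V_\iota$ is primitive.

By (3) the image contains a pseudo-reflection of order $t$. Let $H$ be the normal subgroup generated by its conjugates. By primitivity the restriction to $H$ is isotypic, and since $H$ contains a pseudo-reflection it is irreducible. It is also primitive, because elements of order $t>n$ fix every block.

By Wagner's theorem [32], or Dickson's if $n=2$, a finite primitive group generated by pseudo-reflections of prime order $t>5$, $t\neq p$, has derived group conjugate to some $\SL_n(q)$ or $\SU_n(q)$. This subgroup is normal in the image. Projectively it has index at most $n$ in $H$, so its order is divisible by $t$. \qed

\section{In which the second factor is adapted to a given congruence}

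In this section and the next we fix $n\geq2$ and work under the following hypothesis.

\medskip\noindent{\bf (H)} $F\subset L$ are CM fields containing $\Q(\sqrt{-1},\sqrt7)$, and the places of $L$ above $2$ and $3$ are split over $L^+$. $W$ is a form of rank $d$ over $L$, Steinberg above $2$ and $3$ and unramified elsewhere. At each embedding its Hodge--Tate weights differ from one another by at least $n$.\medskip

The last condition is a version of the spread weights of [11]. The hypothesis persists if we replace $W$ by a conjugate, or $F,L$ by $F',LF'$ with $F'/F$ solvable.

Call a form $V$ over $F$ {\it admissible} if it has rank $n$ and weight zero and is Steinberg somewhere. Then $V\otimes W$, meaning the system $V_\iota|_{G_L}\otimes W_\iota$, is regular, and it is Lie-irreducible by Lemma \ref{reg}. Call such a $V$ {\it good} if $V\otimes{}^\gamma W$ is automorphic for all $\gamma\in\Aut(\C)$. By (F1), goodness is preserved by conjugating $V$, and it ascends and descends along solvable extensions.

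\begin{prop}\label{transfer}
Let $V,V'$ be admissible. Suppose that $V_\iota$ and $V'_\iota$ are linked at all finite places, and that $\bar V_\iota\cong\bar V'_\iota$ is $t$-large, with $t$ sufficiently large in terms of $n$, $d$ and $[L:F]$. Then $V$ is good if and only if $V'$ is.
\end{prop}

Proof: let $p$ be the characteristic of $\iota$. We show that $V\otimes W$ is automorphic if and only if $V'\otimes W$ is; the same argument applies to each conjugate of $W$. As $t>[L:F]$, the restriction of $\bar V_\iota$ to $G_L$ is $t$-large.

If $d>1$, we first modify $W$. Let $\Omega$ be the compositum of the extensions of $L$ of degree at most $d$ unramified outside $6p$. Let $\alpha$ generate a power of a place above $2$ or $3$ not dividing $p$. Then $\alpha$ and $\alpha^c$ are multiplicatively independent. Choose a prime $t'\equiv1\pmod4$, large with respect to all these data, in the sets given by (F4) for $V\otimes W$ and $V'\otimes W$.

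By Kummer theory and Chebotarev's theorem there are places $u_*$ and $u_g$, for $g\in\Gal(\Omega/L)$, with these properties. They have degree one and distinct large residue characteristics congruent to $1$ modulo $t'$. The Frobenius class of $u_g$ contains $g$. The element $\alpha^c$ is a $t'$-th power modulo all of them, while $\alpha$ is a $t'$-th power modulo each $u_g$ and not modulo $u_*$.

By (F3) and Lemma \ref{lifts}, $W$ is congruent modulo a prime above $t'$ to a form $W'$ with the same weights and Steinberg places, of type $\bigoplus_{j=1}^d\chi^j$ at each $u_g$, of type $\chi\oplus1^{d-1}$ at $u_*$, and unramified elsewhere. Here $\chi$ denotes a character of order $t'$. By (F2), replacing $W$ by $W'$ affects the automorphy of neither product. By Lemma \ref{cft}, $\bar W'_\iota$ is irreducible. The action on any system of blocks is unramified outside $6p$, since $t'>d$. So $\bar W'_\iota$ is $t'$-large by Lemma \ref{large}. If $d=1$, put $W'=W$.

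The representations $V_\iota\otimes W'_\iota$ and $V'_\iota\otimes W'_\iota$ are regular, pure, totally odd and linked everywhere. Their common reduction has ample image by Lemma \ref{ample}. Twist both by an algebraic character $\psi$ with $\psi\psi^c=\eps^{-(n-1)(d-1)}$, and apply Theorem \ref{alt}. \qed

\section{In which we build a space where every congruence is safe}

Let $\Sigma$ be a finite $c$-stable set of finite places of $F$ such that:

\medskip\noindent{\bf (S1)} The places of $\Sigma$ are split over $F^+$, and the number of places of $F^+$ below them is even and at least $4$.

\medskip\noindent{\bf (S2)} Every finite place outside $\Sigma$ is unramified over $\Q$ and has residue characteristic greater than $n^2$.\medskip

Let $S$ be the set of primes below $\Sigma$. Let $\Omega$ be the compositum of the extensions of $F$ of degree at most $n$ unramified outside $S$. We make four choices in turn.\medskip

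{\it Units.} Let $\mathcal E$ be the group of $\Sigma$-units of $F$. Let $\mathcal B$ be the finite set of homomorphisms $\beta:\mathcal E\to\tilde F^\times$ of the form
$$\beta(\alpha)=\prod_{\sigma:F\to\tilde F}\sigma(\alpha)^{b_\sigma}\prod_{w\in\Sigma}q_w^{\,b_w{\rm ord}_w(\alpha)},\qquad |b_\sigma|,|b_w|\leq n^3 .$$
A finitely generated abelian group is not a finite union of subgroups of infinite index. So there is $\alpha_0\in\mathcal E$ with $\beta(\alpha_0)\neq1$ for all $\beta\in\mathcal B$ of infinite image. Let $S^+$ consist of $S$ and the primes below the divisors of these numbers $\beta(\alpha_0)-1$. By (S1), both eigenspaces of $c$ on $\mathcal E\otimes\Q$ have dimension at least $3$. Hence there are $\alpha_1,\alpha_2\in\mathcal E$ such that $\alpha_1,\alpha_1^c,\alpha_2,\alpha_2^c$ are independent modulo the span of $\alpha_0,\alpha_0^c$.\medskip

{\it Two primes.} Let $P_{\rm top}$ be the top-degree part of the polynomial in (F7). Fix $b\in\Z^n$ with distinct entries and $P_{\rm top}(b)\neq0$. Let $t_1,t_2$ be any two distinct primes congruent to $1$ modulo $4$ and sufficiently large with respect to everything chosen so far. In particular they lie outside $S$, Proposition \ref{transfer} applies to them, and they divide none of
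$$[\Omega:F],\quad P_{\rm top}(b),\quad b_i-b_j\ (i\neq j),\quad \#\mu(\tilde F),\quad \#k(\mathfrak p)^\times,$$
where $\mathfrak p$ runs over the primes of $\tilde F$ above $S^+$. Put $e=t_1t_2$.\medskip

{\it Places.} Choose a set $U$ of places $u(r,i,g)$ of $F$, for $r,i\in\{1,2\}$ and $g\in\Gal(\Omega/F)$. They have degree one, and distinct residue characteristics which are congruent to $1$ modulo $e$ and large with respect to all previous choices. We require that:\\
- the Frobenius class of $u(r,i,g)$ contains $g$;\\
- $\alpha_0,\alpha_0^c,\alpha_1^c,\alpha_2^c$ are $e$-th powers modulo every $u\in U$;\\
- $\alpha_r$ is a $t_i$-th power modulo $u\in U$ if and only if $u\neq u(r,i,1)$.\\
Such places exist by Chebotarev's theorem. Indeed $F(\mu_e,\mathcal E^{1/e})$ has Galois group ${\rm Hom}(\mathcal E,\mu_e)$ over $F(\mu_e)$, and it is linearly disjoint from $\Omega$ over $F$.\medskip

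{\it Types.} For $u=u(r,i,g)$, take characters $\chi,\chi'$ of $k(u)^\times$ of orders $t_i$ and $t_{3-i}$, and put
$$\tau_u=\chi\chi'^{\,b_1}\oplus\chi'^{\,b_2}\oplus\cdots\oplus\chi'^{\,b_n}.$$
Its $t_i$-part is $\chi\oplus1^{n-1}$, and its $t_{3-i}$-part is multiplicity-free.

This type is generic. Indeed, for any $\iota$ above $q_u$, its exponents are $a_j=(q_u-1)x_j/e$ with $0\leq x_j<e$, where $x$ is congruent modulo $t_{3-i}$ to a non-zero multiple of $b$. The integer $e^{\deg P}P(-x/e)$ is congruent to $P_{\rm top}(-x)$ modulo $t_{3-i}$, so it is non-zero. It is bounded independently of $q_u$, and $a\equiv-x/e\pmod{q_u}$. Hence $P(a)\not\equiv0\pmod{q_u}$.

\medskip\noindent{\bf Definition}: $\mathcal A$ is the set of forms over $F$ of rank $n$ and weight zero which are Steinberg at $\Sigma$, of type $\tau_u$ at each $u\in U$, and unramified outside $\Sigma\cup U\cup U^c$. The set $\mathcal A_1$ is defined in the same way with the $t_1$-parts of the types.

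\begin{prop}\label{always}
If $V\in\mathcal A$, then $\bar V_\iota$ is $t_1$-large or $t_2$-large for every $p$ and $\iota$. If $V\in\mathcal A_1$ and $p=t_2$, then $\bar V_\iota$ is $t_1$-large.
\end{prop}

Proof: choose $i$ with $t=t_i\neq p$, and $r$ such that no place $u(r,\cdot,\cdot)$ divides $p$.

Suppose that $\bar V_\iota$ is reducible. Lemma \ref{cft}, applied to $\alpha_r$, shows that $p\notin S^+$. Let $\theta$ be the character in the proof of that lemma, and let $v\mid p$. We apply (F8) to the determinants of the local constituents.

If $v\notin U\cup U^c$, we find that on units $\theta_v$ is a product of powers of the embeddings of $k(v)$, with exponents of absolute value at most $n^3$. If $v\in U\cup U^c$, write $\theta=\bar\eps^{\,a}$ on inertia. Over a totally ramified extension of degree $e$, the representation becomes crystalline and $\bar\eps$ becomes the $e$-th power of the fundamental character of level one. So $ea\equiv a'\pmod{p-1}$ with $|a'|\leq en^3$. As $e\mid p-1$, we have $e\mid a'$. Thus $\theta_v$ has the same shape as before, up to a character of order dividing $e$.

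Reciprocity now gives $\beta\in\mathcal B$ and a prime $\mathfrak p\mid p$ of $\tilde F$ such that
$$\beta(\alpha)\bmod\mathfrak p=\lambda(\alpha)\qquad\mbox{for all }\alpha\in\mathcal E,$$
where $\lambda$ is a product of characters of order dividing $e$ of the groups $k(u)^\times$, $u\in U\cup U^c$. Since $\lambda(\alpha_0)=1$ and $p\notin S^+$, the image of $\beta$ is finite. But $\lambda(\alpha_r)$ has order divisible by $t$, because $u(r,i,1)$, and no other place, contributes to its $t$-part. So $t$ divides $\#\mu(\tilde F)$, a contradiction.

Thus $\bar V_\iota$ is irreducible. The action on a system of blocks is unramified at the places of $U\cup U^c$ prime to $p$, since $t_1,t_2>n$. If $p\notin S$, it is unramified above $p$ by Lemma \ref{blocks}. So it factors through $\Gal(\Omega/F)$. Now apply Lemma \ref{large}, using the places $u(r,3-i,g)$ for (2) and $u(r,i,1)$ for (3). \qed

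\begin{cor}\label{safe}
Let $V,V'\in\mathcal A$ satisfy $\bar V_\iota\cong\bar V'_\iota$ for some $\iota$. Then $V$ is good if and only if $V'$ is.
\end{cor}

Proof: at most one place of $U$ divides $p$. If there is one, replace $V$ by the conjugate given by Proposition \ref{links}(d), which does not affect goodness. By (S2), cases (a), (b) and (c) of that proposition give links at all other places. Conclude by Propositions \ref{always} and \ref{transfer}. \qed

\section{In which the space is shown to be connected}

We need one more condition on $\Sigma$. Let $J$ be the norm one torus of $F/F^+$. Let $C$ be the quotient of $J(\A^\infty_{F^+})$ by $J(F^+)$ and the maximal compact subgroup. This finite group is generated by the images of the groups $J(F_v^+)$ at split places, and by weak approximation these places may be taken outside any finite set.

For a finite set $X$ of finite places of $F^+$, let $\mathcal Z_X$ be the set of algebraic numbers $z$ of degree at most $n$ over $F$, of absolute value $1$ at all infinite places, such that $q_vz$ is integral for some $v\in X$. This set is finite.

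\medskip\noindent{\bf (S3)} There is a non-empty finite set $X$ of split places of $F^+$, not below $\Sigma$, which generate $C$, such that some place of $\Sigma$ splits completely in $F(\mathcal Z_X)$.\medskip

We fix $X$ before choosing $U$, so that no place of $U$ lies above $X$.

\begin{teo}\label{conn}
Under (S1)--(S3), any two members of $\mathcal A$ are joined by a finite chain of congruences between members of $\mathcal A$.
\end{teo}

Proof: {\it The group.} Since $[F^+:\Q]$ is even and (S1) holds, [10], Section 3.3, provides a central division algebra $D$ of degree $n$ over $F$ with an involution of the second kind, such that $D$ is a division algebra at $\Sigma$ and split elsewhere. Its unitary group $G$ is compact at infinity and quasi-split at the finite places not below $\Sigma$. Let $K=\prod K_v$, with $K_v$ the unit group of the maximal order below $\Sigma$ and hyperspecial elsewhere.

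For $u\in U$, let $\sigma_u$ be the irreducible principal series of $\GL_n(k(u))$ attached to $\tau_u$. An irreducible smooth representation of $\GL_n(F_u)$ contains $\sigma_u$ exactly when it has type $\tau_u$. If $\tau_u\otimes\xi\cong\tau_u$, then $\xi^n=\xi^e=1$, so $\xi=1$. Hence $\sigma_u$ stays irreducible on $\SL_n(k(u))$.

Let $\Lambda$ be a $K$-stable $\OO_E$-lattice in $\sigma=\bigotimes\sigma_u^\vee$, where $E\subset\C$ is now a large number field. Put
$$M=\{f:G(F^+)\backslash G(\A^\infty_{F^+})\to\Lambda\ \mid\ f(gk)=\sigma(k)^{-1}f(g)\mbox{ for }k\in K\}.$$
Let $\mathbb T$ be the $\OO_E$-algebra generated by the Hecke operators on $M$ at the split places not below $\Sigma\cup U$.

By base change, descent and the Jacquet--Langlands correspondence ([10], Propositions 3.3.1 and 3.3.2), the eigensystems of $\mathbb T$ are exactly those of the members of $\mathcal A$. Two comments are needed. First, the base change of an eigenform is discrete, and it is cuspidal because $\tau_u$ is multiplicity-free. Second, descent holds for any choice of hyperspecial subgroups at the inert places. Indeed, as $D$ is a division algebra, every centralizer in $G$ is a unitary group over a field, so its Kottwitz group is trivial and the trace formula of $G$ is stable [21]. The spectrum is therefore invariant under $G^{\rm ad}(F_v^+)$, which permutes the hyperspecial subgroups transitively.

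We may assume $M\neq0$. Two components of $\Spec\mathbb T$ meet exactly when their eigensystems are congruent. So we must show that an idempotent $\eta\in\mathbb T$ is $0$ or $1$.\medskip

{\it Short elements are central.} Let $v\in X$, and write $K_v\,{\rm diag}(\varpi_v,1,\dots,1)K_v=\coprod h_iK_v$. Suppose that $\gamma\in G(F^+)$ lies in $gKg^{-1}$ or in $gh_jKh_i^{-1}g^{-1}$. Its eigenvalues belong to $\mathcal Z_X$. By (S3), some $w\in\Sigma$ splits completely in the field $F(\gamma)$. But $F(\gamma)\otimes_FF_w$ embeds in the division algebra $D_w$, so it is a field. Hence $\gamma\in F$. Its determinant at $v$ is a unit, so $\gamma$ is a central element of $K$.

This has two consequences. First, the stabilizers $G(F^+)\cap gKg^{-1}$ are central and all equal. They act trivially on $\Lambda$ because $M\neq0$. So $M=\bigoplus_xM_x$, where $x$ runs over $G(F^+)\backslash G(\A^\infty_{F^+})/K$ and $M_x\cong\Lambda$ consists of the functions supported on $x$. Second, for every $g$, the elements $gh_i$ lie in distinct double cosets.\medskip

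{\it The idempotent acts pointwise.} For each embedding $E\to\C$, choose a $K$-invariant positive definite Hermitian form on $\Lambda\otimes_{\OO_E}\C$. Summing real parts over embeddings and double cosets makes $M$ a Euclidean lattice in which the $M_x$ are orthogonal. The Hecke operators are normal, so $\eta$ is an orthogonal projector.

Following [20], call $f\in M$ {\it indecomposable} if it is not the sum of two non-zero orthogonal elements of $M$. By induction on the norm, such elements span $M$. Each of them lies in a single $M_x$. Each satisfies $\eta f\in\{0,f\}$, since $f=\eta f+(1-\eta)f$. So $\eta$ preserves every $M_x$. In other words,
$$(\eta f)(g)=\eta(g)f(g),$$
where the idempotents $\eta(g)\in{\rm End}(\Lambda)$ satisfy $\eta(\gamma gk)=\sigma(k)^{-1}\eta(g)\sigma(k)$ for $\gamma\in G(F^+)$ and $k\in K$.\medskip

{\it The idempotent is constant.} Commutation with the Hecke operator at $v\in X$ gives
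$$\sum_i\bigl(\eta(gh_i)-\eta(g)\bigr)f(gh_i)=0\qquad\mbox{for all }f\in M.$$
The values $f(gh_i)$ can be chosen independently, so $\eta(gh_i)=\eta(g)$. Thus $\eta(g)$ is right invariant under $G(F_v^+)\cong\GL_n(F_v^+)$.

The derived group $G^1$ is simply connected, so by strong approximation $\eta(g)$ is right invariant under $G^1(\A^\infty_{F^+})$. In particular $\eta(g)$ commutes with $\prod_u\SL_n(k(u))$. It is therefore the scalar $0$ or $1$, and right invariant under $K$.

The reduced norm maps $K$ onto the maximal compact subgroup of $J(\A^\infty_{F^+})$. By the Hasse principle for $G^1$, it maps $G(F^+)$ onto $J(F^+)$. So $\eta(g)$ depends only on the image of $g$ in $C$. Since $X$ generates $C$, it is constant. \qed

Together with Corollary \ref{safe}, this shows that {\it if one member of $\mathcal A$ is good, then all are}.

\section{Completing the proof: entering the space from both ends}

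Partial products of a regular irreducible tensor product are regular and irreducible. So, by induction on $m$ starting from the trivial character, it suffices to treat one factor over a subfield $F\subset L$ and one factor over $L$. Adjoin to $F$ and $L$ an imaginary quadratic field over which the product stays irreducible, and twist ([10], Lemma 4.1.4). By (F1) we are reduced to a regular product $V\otimes W$, irreducible for one $\iota$, where $V$ is a form of rank $n$ over $F$ and $W$ is a form of rank $d$ over $L$. The case $n=1$ is a twist, so let $n\geq2$.\medskip

{\it Step 1: weights.} By (F5) and (F4), choose a large prime $\ell$, unramified in $L$, and $\iota$ above it, such that both factors are Fontaine--Laffaille and $\bar V_\iota\otimes\bar W_\iota$ is irreducible on $G_{L(\zeta_\ell)}$. By (F6), make a solvable extension of $F$, linearly disjoint from the field cut out over $L(\zeta_\ell)$ by these reductions, after which:\\
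- $F/F^+$ is unramified at all finite places, and split above $2$, $3$ and $\ell$;\\
- $\bar V_\iota$, $\bar W_\iota$ and $\bar\eps$ are locally trivial above $2$, $3$ and $\ell$, and unramified elsewhere.

Apply (F3) to each factor, with Steinberg lifts above $2$ and $3$. Above $\ell$, take the lift $\bigoplus_{j<n}\eps^{-j}$ for $V$ and $\bigoplus_{j<d}\eps^{-nj}$ for $W$. The new product is regular, and by (F1) and (F2) it suffices to prove that it is automorphic. It is Lie-irreducible, so we may also adjoin $\sqrt{-1}$ and $\sqrt7$. Now (H) holds, and it suffices to show that a given admissible form $V^{(1)}$ is good.\medskip

{\it Step 2: a good form.} Choose a totally real cyclic extension of $\Q$ of degree $n$, linearly disjoint from $L$, and let $F_1$ be its compositum with $F$. By [5], Lemma A.2.5, there is an algebraic character $\psi$ of $G_{F_1}$ with $\psi\psi^c=\eps^{1-n}$ whose weights above each embedding of $F$ are $0,\dots,n-1$. Its induction to $G_F$ is irreducible, even on $G_L$, and by [4] it comes from a form $V^{(0)}$ of weight zero. For each $\gamma$, the product
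$$V^{(0)}\otimes{}^\gamma W=\Ind_{G_{LF_1}}^{G_L}(\psi\otimes{}^\gamma W)$$
is regular and, by Lemma \ref{reg}, irreducible. It is automorphic by cyclic base change and induction [4].

Apply Step 1 to $V^{(0)}$, leaving $W$ unchanged, with $\ell$ given by (F4) for these finitely many products. We obtain an admissible good form $V^{(2)}$ over a solvable extension, which we rename $F$.\medskip

{\it Step 3: Steinberg places.} By Lemma \ref{prim}, choose a large prime $\ell\equiv1\pmod4$, and $\iota$ above it, such that all the products $V^{(i)}\otimes{}^\gamma W$, $i=1,2$, have primitive reduction and Fontaine--Laffaille factors. Let $k$ be a finite field containing all eigenvalues of both $\bar V^{(i)}_\iota$. Put $\nu=\#k^\times$, which is even and prime to $\ell$. Let $S_0$ consist of the primes that are at most $n^2$, divide $\nu$, or ramify in $F$ or in one of the $V^{(i)}$.

By (F6) there is a solvable $F'/F$, split at $\ell$, which leaves the residual images of all these products unchanged, and such that the places above $S_0$ are split over $F'^+$, with $\bar V^{(i)}_\iota$ and $\bar\eps$ locally trivial there. Let $S_1$ consist of $S_0$ and the primes ramified in $F'$.

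We must also prepare the places above $S_1\setminus S_0$, without creating more ramified primes. Let $F''$ be the compositum of $F'$ with sufficiently high layers of the cyclotomic $\Z_r$-extensions of $\Q$, for the primes $r\mid\nu$. It is unramified over $\Q$ outside $S_1$. Above $S_1\setminus S_0$, the residue degrees of $F''/F'$ and $F''^+/F'^+$ are divisible by $\nu$. So at every place $v$ of $F''$ above $S_1$, both $\bar V_\iota^{(i)}$ are unramified with unipotent Frobenius, $q_v\equiv1\pmod\ell$, and $v$ is split over $F''^+$.

The extension $LF''(\zeta_\ell)/LF'$ is abelian of degree prime to $\ell$. The residual products stay irreducible over it. Otherwise one of them would be isomorphic to a non-trivial twist of itself, and so imprimitive.

Rename $F''$ as $F$. Choose $X$ generating $C$, away from $S_1$. Choose a further large prime $s$ that splits completely in $F(\mathcal Z_X,\zeta_\ell)$ and in the fields cut out by the $\bar V^{(i)}_\iota$. Let $\Sigma$ consist of all places above $S_1$ and of one or two conjugate pairs above $s$, according to the parity needed in (S1). Since $S_1$ contains $2$, $3$ and $7$, conditions (S1)--(S3) all hold.

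By (F3) and Lemma \ref{lifts}(a), we may replace each $V^{(i)}$ by a congruent form of weight zero, Steinberg at $\Sigma$ and unramified elsewhere. By (F2) this does not affect goodness.\medskip

{\it Step 4: types.} Carry out the construction of Section 7, taking $t_1$ in the sets given by (F4) for the products $V^{(i)}\otimes{}^\gamma W$. By (F3) and Lemma \ref{lifts}(b), each $V^{(i)}$ is congruent modulo a prime above $t_1$ to a member of $\mathcal A_1$. By (F2) this does not affect goodness.

By Proposition \ref{always}, the new forms are $t_1$-large in characteristic $t_2$. So (F3) and Lemma \ref{lifts}(b) apply again, and each is congruent modulo a prime above $t_2$ to a member of $\mathcal A$. The two sides of this congruence are linked everywhere by Proposition \ref{links}(a)--(c). By Proposition \ref{transfer}, goodness is again unaffected.

Both forms now lie in $\mathcal A$, and the second is good. By Theorem \ref{conn} and Corollary \ref{safe}, so is the first. This proves Theorem \ref{main}. \qed

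Proof of Corollary \ref{hilbert}: if $f_i$ does not have CM, then $\Symm^{a_i}r_\iota(f_i)$ is Lie-irreducible, and it is automorphic by [26], Theorem A. By Lemma \ref{reg}, the product of these factors and of at most one CM factor is irreducible, so Theorem \ref{main} applies to it.

Tensoring with a further CM factor amounts to a quadratic base change, a twist and an automorphic induction, all of which preserve isobaric automorphy [4]. The result is invariant under twisting by a non-trivial quadratic character $\delta$. A constituent $\xi$ of rank one would thus be accompanied by $\xi\delta$, contradicting regularity. So in all cases the cuspidal constituents have rank at least $2$, and the $L$-function is entire. \qed

Proof of Corollary \ref{bc}: the Galois representation of the newform is either Lie-irreducible or induced from a CM field with distinct weights. In both cases it stays irreducible over a totally real extension. Apply Theorem \ref{main} with $m=1$. \qed

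\section{Bibliography}

{\parindent=0pt\parskip=2pt

[1] Allen, P., {\it Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. {\bf 165} (2016)

[2] Andersen, H., J\o rgensen, J., Landrock, P., {\it The projective indecomposable modules of $\SL(2,p^n)$}, Proc. London Math. Soc. {\bf 46} (1983)

[3] Arias-de-Reyna, S., Dieulefait, L., P\'erez, J., {\it Automorphy of $\GL_2\otimes\GL_n$ in the self-dual case}, arXiv:1611.06918

[4] Arthur, J., Clozel, L., {\it Simple algebras, base change, and the advanced theory of the trace formula}, Annals of Math. Studies {\bf 120} (1989)

[5] Barnet-Lamb, T., Gee, T., Geraghty, D., Taylor, R., {\it Potential automorphy and change of weight}, Annals of Math. {\bf 179} (2014)

[6] Barnet-Lamb, T., Geraghty, D., Harris, M., Taylor, R., {\it A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS {\bf 47} (2011)

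[7] Calegari, F., {\it Even Galois representations and the Fontaine--Mazur conjecture. II}, JAMS {\bf 25} (2012)

[8] Caraiani, A., {\it Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. {\bf 161} (2012); {\it Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory {\bf 8} (2014)

[9] Caruso, X., Savitt, D., {\it Polygones de Hodge, de Newton et de l'inertie mod\'er\'ee des repr\'esentations semi-stables}, Math. Annalen {\bf 343} (2009)

[10] Clozel, L., Harris, M., Taylor, R., {\it Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IHES {\bf 108} (2008)

[11] Dieulefait, L., {\it Automorphy of $m$-fold tensor products of $\GL(2)$}, arXiv:1212.4423

[12] Dieulefait, L., {\it Automorphy of $\Symm^5(\GL(2))$ and base change}, J. Math. Pures Appl. {\bf 104} (2015)

[13] Dieulefait, L., {\it How to facet a gemstone: from potential modularity to modularity lifting}, arXiv:2611.32569

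[14] Dieulefait, L., Guill\'an-Rial, J., {\it Langlands base change for Hilbert modular forms over five real quadratic fields}, arXiv:2612.48876

[15] Dieulefait, L., Pacetti, A., {\it Connectedness of Hecke algebras and the Rayuela conjecture: a path to functoriality and modularity}, in ``Arithmetic and Geometry'', LMS Lecture Notes {\bf 420} (2015)

[16] Khare, C., Wintenberger, J.-P., {\it Serre's modularity conjecture (I)}, Invent. Math. {\bf 178} (2009)

[17] Kim, H., Shahidi, F., {\it Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, Annals of Math. {\bf 155} (2002)

[18] Kisin, M., {\it Potentially semi-stable deformation rings}, JAMS {\bf 21} (2008)

[19] Kisin, M., {\it Moduli of finite flat group schemes, and modularity}, Annals of Math. {\bf 170} (2009)

[20] Kneser, M., {\it Zur Theorie der Kristallgitter}, Math. Annalen {\bf 127} (1954)

[21] Kottwitz, R., {\it Stable trace formula: elliptic singular terms}, Math. Annalen {\bf 275} (1986)

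[22] Labesse, J.-P., {\it Changement de base CM et s\'eries discr\`etes}, in ``On the stabilization of the trace formula'', International Press (2011)

[23] Le, D., Le Hung, B. V., Levin, B., Morra, S., {\it Local models for Galois deformation rings and applications}, Invent. Math. {\bf 231} (2023)

[24] Mazur, B., {\it Modular curves and the Eisenstein ideal}, Publ. Math. IHES {\bf 47} (1977)

[25] Nekov\'a\v r, J., {\it On $p$-adic height pairings}, S\'eminaire de Th\'eorie des Nombres, Paris 1990--91, Progress in Math. {\bf 108} (1993)

[26] Newton, J., Thorne, J., {\it Symmetric power functoriality for Hilbert modular forms}, arXiv:2212.03595

[27] Patrikis, S., Taylor, R., {\it Automorphy and irreducibility of some $l$-adic representations}, Compositio Math. {\bf 151} (2015)

[28] Ramakrishnan, D., {\it Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\SL(2)$}, Annals of Math. {\bf 152} (2000)

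[29] Serre, J.-P., {\it Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. {\bf 15} (1972)

[30] Thorne, J., {\it On the automorphy of $l$-adic Galois representations with small residual image}, J. Inst. Math. Jussieu {\bf 11} (2012)

[31] Thorne, J., {\it A $2$-adic automorphy lifting theorem for unitary groups over CM fields}, Math. Z. {\bf 285} (2017)

[32] Wagner, A., {\it Collineation groups generated by homologies of order greater than $2$}, Geom. Dedicata {\bf 7} (1978)

}

\end{document}
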